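# On epidemic thresholds of trees, with applications to SIS epidemics with general infectious periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the SIS (susceptible → infective → susceptible) epidemic on an arbitrary infinite, locally finite tree, with infectious periods distributed as a random variable $Q$ of mean one. For exponential $Q$, that is, for the contact process, we determine the critical infection rate of every tree up to an absolute constant factor. It is given by a cutset criterion in which each path is weighted by the subtrees hanging from it. No assumption is made on the degrees or the symmetry of the tree. We deduce that passing from exponential periods to a general $Q$ lowers the threshold by a factor of at most order $\sqrt{\mathrm E[Q^2]}$, and we show that this order is attained. For laws with bounded hazard rate, the threshold is therefore insensitive to $Q$ up to constants, on all trees, if and only if $Q$ has finite variance.

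*Keywords:* SIS epidemic; contact process; critical value; branching number; insensitivity.

*Mathematics Subject Classification:* 60K35; 92D30, 60J80.

## 1. Introduction

Which features of an epidemic model are unaffected when the distribution of the infectious period $Q$ is changed and its mean is kept fixed? Ball, Britton and Neal [1] showed that the mean duration and mean size of a homogeneously mixing SIS epidemic are *insensitive* in this sense, and so is the threshold of the household SIS epidemic. Their argument rests on detailed balance, which fails on a contact network as small as a path with three vertices. It therefore does not say whether the threshold of a network is insensitive, even approximately.

There are two obstacles. First, for general $Q$ the usual monotone coupling breaks down; see Garcia, Luiz and Machado [6] for constant $Q$ on $\mathbb Z^d$. Second, even for exponential $Q$ and even on trees, the order of magnitude of the threshold has been known only for special families.

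Pemantle [14] treated regular trees and a number of inhomogeneous examples. On Galton–Watson trees the threshold is positive exactly when the offspring law has an exponential tail (Huang and Durrett [8]; Bhamidi, Nam, Nguyen and Sly [4]), and Nam, Nguyen and Sly [13] found its asymptotics for concentrated offspring laws of large mean. For general graphs there are one-sided criteria: for extinction, through cumulative merging (Ménard and Singh [12]), and for survival, through the percolation threshold (Jahnel, Lüchtrath and Mönch [9]). By contrast, Lyons [11] showed that the percolation threshold of every tree is the reciprocal of its branching number. That number is not enough for SIS epidemics, because a vertex of degree $k$ retains the infection for a time exponential in $\lambda^2k$, where $\lambda$ is the infection rate [3].

This paper gives an analogue of Lyons's theorem, up to an absolute constant, and uses it to determine the extent of insensitivity. Section 2 defines a combinatorial quantity $x_c$ and shows that it has the order of the threshold on every tree. Section 3 treats two special cases. On trees of moderate degree, $x_c$ reduces to the reciprocal of the branching number. On chains of stars, the dependence on $\mathrm E[Q^2]$ is sharp. There a more variable infectious period helps the disease, whereas in SIR models it hinders it [16]. The formal proofs of the three lemmas occupy Appendices A, B and C.

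## 2. General model

Let $\mathcal T$ be an infinite, locally finite tree with root $o$, and let $|v|$ be the depth of $v$. Initially only $o$ is infected. Infectious periods are independent copies of a positive random variable $Q$, with $\mathrm E[Q]=1$ and $m=\mathrm E[Q^2]$. An infective contacts each neighbour at rate $\lambda$. A contact infects a susceptible and has no effect on an infective.

The epidemic *survives* if its probability of reaching depth $n$ stays bounded away from zero as $n\to\infty$. Otherwise it *dies out*. Let $\lambda_c(Q)$ be the infimum of the rates at which it survives, and write $\lambda_c$ for this value when $Q\sim\mathrm{Exp}(1)$.

Fix $x\ge0$. For a finite rooted tree $H$, let $Z(H)$ be the sum of $x^{2e(H')}$ over the subtrees $H'$ containing the root, where $e(H')$ is the number of edges. If $H_c$ denotes the tree formed by $c$ and its descendants, then
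$$Z(H)=\prod_{c\text{ child of the root}}\bigl(1+x^2Z(H_c)\bigr).\tag{2.1}$$

Let $S$ be a finite subtree of $\mathcal T$ containing $o$, and let $\partial S$ be the set of vertices outside $S$ whose parent is in $S$. For $v\in S$, deleting the edges of the path $o=v_0,\dots,v_{|v|}=v$ splits $S$ into trees $S^{(i)}$ rooted at the $v_i$. Put
$$Y(v)=x^{|v|}\prod_{i=0}^{|v|}Z(S^{(i)}),\qquad \phi_x(S)=\sum_{w\in\partial S}x\,Y(\text{parent of }w),$$
and define
$$x_c=\sup\Bigl\{x:\ \inf_S\phi_x(S)=0\Bigr\}.$$
With $Z$ replaced by $1$, this is the definition of $1/\mathrm{br}(\mathcal T)$, where $\mathrm{br}$ is the branching number. Hence $x_c\le1/\mathrm{br}(\mathcal T)\le1$.

**Theorem 2.1.** *There is an absolute constant $C$ such that the following hold on every tree $\mathcal T$.*

*(a) For every $Q$ with $m<\infty$, the epidemic dies out whenever $\lambda<x_c/(15\sqrt m)$.*

*(b) If $Q$ has hazard rate at most $h$, the epidemic survives whenever $\lambda>Chx_c$.*

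*In particular,*
$$\frac{x_c}{22}\le\lambda_c\le Cx_c,\qquad\text{and}\qquad \lambda_c(Q)\ge\frac{\lambda_c}{15C\sqrt m}\quad\text{for every }Q.$$

Part (b) covers phase-type, lognormal and Pareto laws, and gamma laws with shape at least one. It is not proved here for laws with unbounded hazard rate, such as a constant period. The theorem follows from two lemmas.

**Lemma 2.1.** *Let $\lambda\le1$ and $x=15\sqrt m\,\lambda$. For the epidemic on a finite tree $S$, the mean total time for which $v$ is infected is at most $Y(v)$.*

**Lemma 2.2.** *There are absolute constants $\epsilon,\lambda_0>0$ such that, if $Q\sim\mathrm{Exp}(1)$, $\lambda\le\lambda_0$ and $\inf_S\phi_{\epsilon\lambda}(S)>0$, then the epidemic survives.*

*Proof of Theorem 2.1.* Until it first leaves $S$, the epidemic coincides with the epidemic on $S$. By Lemma 2.1, the mean number of contacts from $S$ to $\partial S$ is at most $\phi_x(S)$. This proves (a).

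Let $Q$ be exponential, so that survival is monotone in $\lambda$. If $x_c<\epsilon\lambda_0$, Lemma 2.2 gives survival for all $\lambda>x_c/\epsilon$. Otherwise $4\le4x_c/(\epsilon\lambda_0)$, and for $\lambda>4$ the process survives along a single ray [7]. This proves (b) for exponential $Q$.

If the hazard rate is at most $h$, recoveries can be obtained by thinning Poisson processes of rate $h$. The epidemic then contains the contact process with recovery rate $h$, and (b) follows by rescaling time. ∎

Here is the heuristic behind the lemmas. An edge on the way to $w$ must be crossed once, at cost $\lambda$. An edge of a side branch is useful only if the infection also comes back, at cost $\lambda^2$. The time for which such a return is pending has mean proportional to $m$, which accounts for the factor $\sqrt m$.

In the other direction, multiplying $\lambda$ by a large constant raises the lifetime of a reservoir of infection to a large power. A large reservoir, once lit, then infects a whole neighbourhood of itself. This leads to a static percolation model, whose threshold obeys a cutset criterion.

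## 3. Special cases

### 3.1. Trees of moderate degree

Suppose that no vertex has more than $\Delta$ children. If $x^2\Delta\le1/e$, induction in (2.1) gives $Z\le e$. Hence
$$\min\Bigl\{\frac1{e\,\mathrm{br}(\mathcal T)},\ \frac1{\sqrt{e\Delta}}\Bigr\}\le x_c\le\frac1{\mathrm{br}(\mathcal T)}.$$
So whenever $\Delta\le\mathrm{br}(\mathcal T)^2$, the thresholds of the contact process and of percolation agree up to an absolute constant, however irregular the tree is.

### 3.2. Chains of stars

**Lemma 3.1.** *Let $Q$ have bounded hazard rate, and let $0<m'<m\le\infty$. There is a tree, consisting of a ray with leaves attached, on which $\lambda_c>0$ and $\lambda_c(Q)\le2200\,\lambda_c/\sqrt{m'}$.*

The reason is that a star with $k$ leaves retains the infection for a time exponential in $m'\lambda^2k$. The formal proof is in Appendix C. Combining Lemma 3.1 with Theorem 2.1 gives the following.

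**Theorem 3.1.** *There is an absolute constant $C$ such that, for every $Q$ with hazard rate at most $h$,*
$$\frac1{C\sqrt m}\le\inf_{\mathcal T}\frac{\lambda_c(Q)}{\lambda_c}\le\frac C{\sqrt m},\qquad \sup_{\mathcal T}\frac{\lambda_c(Q)}{\lambda_c}\le h,$$
*where $\mathcal T$ ranges over the trees with $\lambda_c>0$. In particular, $\lambda_c(Q)/\lambda_c$ is bounded away from $0$ and $\infty$ over all such trees if and only if $\mathrm{var}(Q)<\infty$.*

## Appendix A. Proof of Lemma 2.1

The proof treats a subtree in one of two ways. Either it is a single busy period, as in [4], or each contact starts a fresh copy of it and only the last return is recorded. For exponential periods this combination appears in [17].

On each directed edge $(u,w)$ place Poisson arrows of rate $\lambda$, marked with independent copies of $Q$. In the *particle model*, an arrow from an occupied vertex creates a particle at $w$ whose lifetime is the mark, whether or not $w$ is already occupied. Every infected vertex is occupied, so it suffices to bound occupation times.

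Let $\beta=8\lambda$, so that $\lambda e^{2\lambda}\le\beta$. Working up from the leaves, define for $w\in S$ and $y\in S_w$
$$G(w,y)=\beta^{|y|-|w|}\prod_cf_c,\qquad s_w=\sum_{y\in S_w}G(w,y)^2,\qquad f_w=\min\bigl\{e^{6m\lambda^2s_w},\,1+\beta G(w,w)\bigr\}.$$
The product is over the vertices $c$ that are not on the path from $w$ to $y$ but whose parent is. Call $w$ *light* if the first term attains the minimum, and *heavy* otherwise.

We prove two statements about the particle model on $S_w$, by induction on the height of $S_w$.

**(A1)** Start with one particle at $w$, whose lifetime is independent of the arrows and has any law of mean one. Then the mean occupation time of $y$ is at most $G(w,y)$. The same bound holds for the occupation time of $w$ when the particle starts at $y$.

**(A2)** Start with one particle at $w$, of lifetime $Q$. Then
$$b_w:=\int_0^\infty(1+t)\,\mathrm P(w\text{ is occupied at }t)\,dt\le6ms_w.$$

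*Proof of (A1).* Let $K$ be obtained from the path between $w$ and $y$ by repeatedly adding heavy children. Root $K$ at the starting vertex.

Let $c\notin K$ be a child of $u\in K$, so that $c$ is light. Let every arrow from $u$ to $c$ start an independent copy of the particle model on $S_c$, with its own arrows back to $u$. This dominates the original model: at each occupied vertex, the original can use the arrows of the oldest copy present there. Let $R_c$ be the time from the start of a copy until the last particle that it creates at $u$ dies, with $R_c=0$ if it creates none. Bounding a maximum by a sum gives $\mathrm E[R_c]\le\lambda b_c$. By (A2) for $c$, we have $\lambda\mathrm E[R_c]\le\log f_c$.

Next define busy periods on $K$. An arrow from a busy vertex to a child in $K$ that is not busy makes the child busy, with an amount of work equal to the mark. The root starts busy, with work equal to the initial lifetime. While $u$ is busy it acquires *jobs*, which run in parallel:

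- each further arrow from its parent, and each arrow to its parent, gives a job lasting as long as the mark;
- each arrow to a light child $c\notin K$ gives a job lasting $R_c$.

The work at $u$ decreases at unit rate when $u$ has no job and no busy child, and is frozen otherwise. The busy period ends when the work is finished. A busy vertex has a busy parent, and induction over the arrows shows that every occupied vertex of $K$ is busy.

Let $B_u$ be the mean busy period of $u$. While $u$ is busy, its jobs form an $M/G/\infty$ queue, of load $L_u$ say. Each child $c$ in $K$ alternates between $\mathrm{Exp}(\lambda)$ idle periods and busy periods. These processes are independent. If they are continued for ever, the long-run fraction of time for which all are idle is $e^{-L_u}\prod_c(1+\lambda B_c)^{-1}$. The all-idle state is a regeneration state with exponential holding time, and the mean work is one. The renewal-reward theorem therefore gives
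$$B_u=e^{L_u}\prod_c(1+\lambda B_c).$$

Let $a_u$ be the mean time for which the target vertex is busy during a busy period of $u$. At the target, $a_u=B_u$. If the target is reached from $u$ through the child $c$, the same argument gives $a_u=B_u\lambda a_c/(1+\lambda B_c)$.

Now $e^{L_u}\le e^{2\lambda}\prod f_c$, the product being over the light children outside $K$, and the factor $e^{2\lambda}$ is absent at the root. Induction from the leaves gives $1+\lambda B_c\le f_c$ for every $c\in K$ off the path. Multiplying along the path yields (A1).

*Proof of (A2).* Suppose $w$ is occupied at time $t$. Then at every time $r<t$ there is a living particle which, itself or through arrows after $r$, causes $w$ to be occupied at $t$. Cut the remaining life $\rho$ of a particle at $y$ into unit intervals. By (A1), that particle causes a mean future occupation time of at most $(1+\rho)G(w,y)$ at $w$. Also $\mathrm E\int_0^Q(1+\rho)\,d\rho\le3m/2$. Hence
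$$b_w\le G(w,w)+\frac{3m}2\sum_yG(w,y)\Bigl(1_{\{y=w\}}+\lambda\sum_{u\sim y}G(w,u)\Bigr),$$
where the bracket bounds the mean number of particles at $y$.

If $u$ is the parent of $y$, then
$$\lambda G(w,u)=\frac{\lambda f_y}{\beta G(y,y)}\,G(w,y)\le\frac98\,G(w,y).$$
Each edge appears twice in the double sum, and $1\le G(w,w)\le s_w$. Thus $b_w\le s_w+\frac{3m}2(1+\frac94)s_w\le6ms_w$.

*Conclusion.* Put $z=m\lambda^2s_w$. If $z\le1/12$, then $f_w^2\le e^{12z}\le1+24z$. Otherwise $f_w^2\le2+2\beta^2s_w\le1+140z$. Therefore
$$s_w=\prod_cf_c^2+\sum_c\beta^2s_c\prod_{c'\ne c}f_{c'}^2\le\prod_c(f_c^2+\beta^2s_c)\le\prod_c(1+x^2s_c),$$
with $c$ ranging over the children of $w$. By (2.1), $s_w\le Z(S_w)$, and so $f_w\le1+x^2Z(S_w)$. Since $\beta\le x$, we obtain $G(o,v)\le Y(v)$. ∎

## Appendix B. Proof of Lemma 2.2

We work on $\mathcal T$ truncated at depth $n$, and bound the probability of reaching depth $n$ from below, uniformly in $n$. Put
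$$\ell=\log(1/\lambda),\qquad x=\epsilon\lambda,\qquad q=e^{-1},\qquad \eta_k=\lambda^{2^k}.$$
All constants are absolute. They are chosen in the order $c_1,j_0,K_0$, then $C_1,B,M$, then $\epsilon$, and finally $\lambda_0$. Thus $\lambda$ may always be assumed small. Constants written $c$ or $C$ may change from line to line and do not depend on $B$ or $M$. For a tree $U$, $|U|$ is its number of vertices.

### B.1. Construction of the process

Divide time into *cells* $[s,s+1)$, $s\in\mathbb Z$. For each directed edge $(u,w)$, each cell and each of two colours, take a Poisson process of rate $\lambda/2$ on $[0,1]$. Mark each point with probability $q$. Read this process with a clock that starts at zero in the cell and runs only while $u$ is infected and $w$ is susceptible. When the clock reaches a point, $w$ is infected.

Declare each pair $(w,s)$ *safe* with probability $q$. If $(w,s)$ is safe, the first infection of $w$ that meets cell $s$ lasts to the end of the cell. A later infection in that cell lasts to the end if the point that caused it is marked. An infection outlasts its cell with probability at least $q$, so further independent variables can be used to complete this to the contact process.

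Say that $w$ is *hit* in a cell if it is infected at some time in it. Say that it is *active*, *half-full* or *full* if it is infected for a total time of at least $1/16$, $1/2$ or $1$, respectively. Three rules hold.

- **(R1)** If $w$ is hit in cell $s$ and $(w,s)$ is safe, then $w$ is infected at time $s+1$. If $w$ is infected at time $s$ and $(w,s)$ is safe, then $w$ is full in cell $s$.
- **(R2)** If $u$ is active and $(u,w)$ has a point in $[0,1/16)$, then $w$ is hit in that cell.
- **(R3)** Suppose that some neighbours of $w$ are all infected on a common subset of the cell, of measure $y\ge1/8$. If their edges to $w$ together carry two marked points in $[0,1/16)$, then $w$ is infected for a time at least $y/2$.

Only (R3) needs a proof. If it failed, all these clocks would pass $1/16$. One of the two marked points would then start an infection that is not the first in the cell. That infection would stop its clock below $1/16$ for the rest of the cell, a contradiction.

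Every infection asserted below is *certified*, meaning that it is deduced from these rules. Certificates are events in the independent variables above, and infections from elsewhere cannot invalidate them. Let $\mathcal F_s$ be generated by the variables of the cells before $s$. Only the first colour is used unless stated otherwise.

### B.2. Engines

Let $I_0=\{1\}$, and let $I_j=[16^j,4\cdot16^j]$ for $j\ge j_0$. A finite tree with root $w$ *has rank $j$* if the following holds whenever $s'-s\in I_j$. There is an event of probability at least $q^4/2$, determined by the tree's variables in cells $s,\dots,s'$, on which $w$ is full in cell $s'$ provided that it is hit in cell $s$. By (R1), every tree has rank $0$.

An *engine* at $v$ consists of $k$ children of $v$ which are the roots of disjoint trees of the same rank $j$, where $t=16^j\le\lambda^{-1/2}$. Its *power* is $K=\lambda^2k2^j$. Its variables are those of the $k$ trees and of the edges joining them to $v$. They do not include the safety marks of $v$.

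**Lemma B.1.** *There are constants $c_1,j_0,K_0$ such that, for an engine with $K\ge K_0$, the following hold with $\zeta=\exp(-c_1K2^j)$.*

*(a) For each $s$ there is an event of probability at least $1-\zeta$, determined by the engine's variables in cells $s-2t,\dots,s$, on which $v$ is half-full in cell $s$ if it is active in all cells of $(s-2t,s-t]$.*

*(b) For $R\ge3t$ there is an event of probability at least $3/4-R\zeta$, determined by the engine's variables in cells $0,\dots,R$, on which $v$ is half-full in cells $3t,\dots,R$ if it is active in cell $0$.*

*Proof.* Put $\kappa=\lambda^2k=K2^{-j}$. Suppose $v$ is active in a given set $A$ of at most $t$ cells, with $s-A\subset I_j$. Each child is hit in some cell of $A$ with probability at least $c\lambda|A|$, by (R2). Apply the definition of rank to the first such cell. The children then, independently and each with probability at least $c\lambda^2|A|$, are full in cell $s$ and have a marked point in $[0,1/16)$ on their edge to $v$. By (R3), $v$ is half-full in cell $s$ except with probability
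$$2\exp(-c\kappa|A|).\tag{B.1}$$
Taking $|A|=t$ proves (a). Iterating (a) proves (b) for $j=0$.

For $j\ge j_0$, split the children into two halves. We have $\lambda k\ge\lambda^{-1/2}\ge t$. By Chernoff's inequality, with probability at least $7/8$, in every cell of $[t,2t)$ at least $c\lambda k$ children of the first half are certified full. Given this, (R3) makes $v$ half-full in these cells independently, each with probability at least $c\min(1,\kappa^2)\ge c4^{-j}$. If $j_0$ is large, the set $A$ of such cells has size at least $c4^j$ with conditional probability at least $7/8$.

Apply (B.1) to this set and to the second half of the children, for each $s\in[3t,5t]$. Each failure has probability at most $2\exp(-cK2^j)\le\zeta$. For $s>5t$ use (a). ∎

### B.3. Ranks and units

Put $\Lambda=M\ell/c_1$ and $\alpha=c_1/(100M)$. Let $k_j^*$ be the least integer with $\lambda^22^jk_j^*\ge\max(K_0,2^{-j}\Lambda)$. An engine with $k_j^*$ children of rank $j$ then has $\zeta\le\lambda^M$.

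We assign a number $r(v)$ to each vertex, working up from the leaves. Group the children of $v$ with $r=j$ into $k_j$ pairs, with at most one child left over. Let $K(v)=\max_j\lambda^22^jk_j$, and let $j$ attain the maximum. A *unit* at $v$ is a set of $8k_i^*$ of the pairs with $r=i$, for some $i$. Fix
$$N_v=\sum_i\lfloor k_i/(8k_i^*)\rfloor$$
disjoint units at $v$, and write $N(U)=\sum_{v\in U}N_v$. Define
$$r(v)=\begin{cases}\max\{j+1,\ j_0,\ \lceil\alpha K(v)\rceil\}&\text{if }N_v=0\text{ and }K(v)\ge16K_0,\\ 0&\text{otherwise,}\end{cases}\qquad t_v=16^{r(v)}.$$

In the first case $16K_0\le K(v)<16\cdot2^{-j}\Lambda$. Hence $t_v\le\max\{16\Lambda^4,16^{j_0},16\lambda^{-0.45}\}\le\lambda^{-1/2}$. In all cases,
$$K(v)\le16\Lambda(N_v+1),\quad\text{and $v$ has at most }\lambda^{-3}(N_v+1)\text{ children}.\tag{B.2}$$

In Section B.7 one child of each pair will be *reserved*. The *reserved descendants* of $v$ are its reserved children, their reserved children, and so on. Whatever choice is made, $v$ and its reserved descendants form a tree of rank $r(v)$.

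To see this by induction when $r(v)>0$, require $v$ to be safe in cells $s,s+1,s'-1,s'$. Then apply Lemma B.1(b), from cell $s+1$, to the engine of power $K(v)$ formed by reserved children. If $K_0$ is large then $4t_v\zeta\le1/4$, so the whole event has probability at least $q^4/2$.

**Lemma B.2.** *Let $\epsilon$ be small, and let $H$ be any tree consisting of $v$ and some of its descendants. Then one of the following holds.*

*(i) $Z(H)\le\min\{e^3t_v,\lambda^{-1/4}\}$.*

*(ii) $H$ has a subtree $H'\ni v$ with $|H'|\le4N(H')$ and $Z(H)\le\lambda^{-2N(H')}$.*

*Proof.* For $u\in H$ define, from the leaves up, $W_u=4N_u+\sum_c(W_c-1)$. The sum is over the *rich* children of $u$ in $H$, meaning those with $W_c\ge2$. Other vertices are *poor*. We show by induction that
$$\log Z(H_u)\le\frac\ell4(1+W_u)\ \text{ for all }u,\qquad Z(H_u)\le e^3(3/2)^{r(u)}\ \text{ for poor }u.\tag{B.3}$$

The poor children contribute to $\log Z(H_u)$ at most
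$$x^2e^3\sum_j(3/2)^j(2k_j+1)\le8e^3\epsilon^2K(u)+1\le\frac\ell4(1+N_u),$$
by (B.2), where the sum is over $16^j\le\lambda^{-1/2}$. A rich child $c$ contributes at most
$$\log\bigl(1+e^{\ell(W_c-7)/4}\bigr)\le\frac\ell4(W_c-1).$$
This gives the first inequality in (B.3).

If $u$ is poor, then $N_u=0$ and $u$ has at most one rich child, which has $W_c=2$. Thus $\log Z(H_u)\le8e^3\epsilon^2K(u)+2$. For small $\epsilon$, this is at most $3$ if $K(u)<16K_0$, and at most $2+\alpha K(u)\log(3/2)$ otherwise. This gives the second inequality.

If $v$ is poor, (i) follows because $t_v\le\lambda^{-1/2}$. If $v$ is rich, let $H'$ consist of $v$, its rich children, their rich children, and so on. Then $2\le W_v=4N(H')-|H'|+1$, and (ii) follows. ∎

### B.4. A static model

A *$k$-core* is a sequence of $32\cdot2^k$ vertices, consecutive terms being equal or adjacent, whose vertex set $U$ has $N(U)\ge2^k$. Its *range* is the set of vertices within distance $64\cdot2^k$ of $U$. One of the two halves of a $(k+1)$-core is a $k$-core, and the range of that half contains the whole core.

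The *$k$-regions* are the connected components of the union of the ranges of all $i$-cores with $i\le k$. We let $k$ run from $0$ to the largest level at which a core exists. Regions of different levels are regarded as distinct objects.

Form a directed graph whose nodes are the vertices and the regions. It has *sure* arcs:

- from each vertex with $N_v\ge1$ to its $0$-region;
- from each region to each of its vertices;
- from each $k$-region that contains a $(k+1)$-core to the $(k+1)$-region containing it.

It also has a *random* arc from each vertex to each of its children.

**Lemma B.3.** *Let the random arcs be open independently, those from $v$ with probability $p'_v\ge2e^3xt_v$. Then $o$ is connected to depth $n$ with probability at least $1-\exp(-\frac12\inf_S\phi_x(S))$.*

*Proof.* We follow Duminil-Copin and Tassion [5]. Multiply the probabilities by $u\in[1/2,1]$, and let $F(u)$ be the connection probability. Condition on the set $\Sigma$ of nodes not connected to depth $n$. This set is closed under sure arcs, and the conditioning does not affect the arcs inside it. Russo's formula gives
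$$F'(u)\ge(1-F(u))\min_\Sigma\sum_{v\in\Sigma}\ \sum_{w\notin\Sigma\text{ child of }v}p'_v\,\mathrm P_u(o\to v\text{ in }\Sigma).$$
The minimum is over the closed sets that contain $o$ and avoid depth $n$.

Let $S$ be the component of $o$ among the vertices of $\Sigma$. It suffices to show that the term belonging to each $w\in\partial S$, with parent $v$, is at least
$$xY(v)=\prod_{i=0}^{|v|}xZ(S^{(i)}).$$
Apply Lemma B.2 to each $S^{(i)}$. Put $n_i=0$ if (i) holds or if $i>|v|$. Otherwise put $n_i=N(H'_i)\ge1$, with $H'_i$ as in (ii). We now build a route from $o$ to $w$. Suppose that it has reached $v_i$.

If $n_i=0$, use the arc to the next vertex of the path. Its probability is at least $xZ(S^{(i)})$.

If $n_i\ge1$, let $r$ be the largest integer with $N:=n_i+\dots+n_{i+r-1}\ge r/8$, and let $2^k\le N<2^{k+1}$. A walk from $v_i$ that visits the path vertices with these indices, and tours the corresponding trees $H'_j$, needs at most $r+8N\le16N$ terms. After padding it is a $k$-core.

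Halving this core repeatedly leads to a vertex $z$ with $N_z\ge1$, from which sure arcs lead to the whole range of the core. The vertex $z$ is reached from $v_i$ by at most $32\cdot2^k$ random arcs inside $S$, each of probability at least $x$. Since $\Sigma$ is closed, the range does not contain $w$. Hence $i+64\cdot2^k\le|v|$, and the route may continue from $v_{i+64\cdot2^k}$.

Let $J=[i,i+64\cdot2^k)$. Since $|J|>r$, the maximality of $r$ gives $\sum_{j\in J}n_j<|J|/8$. By Lemma B.2,
$$\prod_{j\in J}xZ(S^{(j)})\le\bigl(x\lambda^{-1/2}\bigr)^{|J|}\le x^{32\cdot2^k}.$$
The right side is at most the probability of the arcs just used. Different steps use different arcs, so multiplying these bounds completes the proof. ∎

### B.5. A one-dimensional estimate

Let $p_1,\dots,p_{d-1}\in(0,1)$ and $\delta_1,\dots,\delta_d\in(0,1]$. Consider independent oriented percolation on the sites $(j,s)$ with $1\le j\le d$, $s\in\mathbb Z$ and $j+s\equiv d \pmod 2$. The diagonal bonds $(j,s)\to(j+1,s+1)$ and $(j+1,s)\to(j,s+1)$ are open with probability $p_j$. The vertical bond $(j,s)\to(j,s+2)$ is closed with probability $\delta_j$. Let $X$ be the number of sites $(d,s)$, $s\ge0$, that can be reached from some site of time at most $0$.

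**Lemma B.4.** *For all $r>0$, $\ \mathrm P(X<r)\le r\,8^d\prod_j\delta_j\prod_jp_j^{-2}$.*

The proof combines a balance equation of Holley–Liggett type [7] with the following theorem of van den Berg, Häggström and Kahn [2, Theorem 4].

> Consider independent bond percolation on a finite planar graph with oriented edges. Let $u_1,\dots,u_k,a_1,\dots,a_i,w,b_1,\dots,b_l$ be the vertices of a face-bounding cycle, in order, and let $U\subset\{u_1,\dots,u_k\}$. Conditionally on $U\to w$, the indicators of the events $U\to a_1,\dots,U\to a_i$ and $U\not\to b_1,\dots,U\not\to b_l$ are positively associated.

*Proof.* Add a column $0$ of sources, with bonds into column $1$ open with probability $\xi$. Call a site *on* if it is reached from a source, and let $\theta_j$ be the probability of this in column $j$. Then $\theta_j\ge p_{j-1}\theta_{j-1}$.

Reveal the sites in order of time, and from left to right at each time. Each site *updates* the state of its column. The law of the states is periodic, and a period contains one update of each column.

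Let $E[a,b]$ be the event that columns $a,\dots,b$ are all off. Let $\Phi[a,b]$ be the mean number of times per period that this event is created. It equals the mean number of times per period that it is destroyed.

The update of column $j$ can create $E[a,b]$ only if its vertical bond is closed and, beforehand, $j$ is the only column of $[a,b]$ that is on. The sources and the current sites of columns $1,\dots,d$ lie in this order on the outer boundary of the revealed graph. Apply the quoted theorem to a finite part of the past, completing the boundary cycle with bonds of probability zero, and pass to the limit. This gives
$$\Phi[a,b]\le\sum_{j=a}^b\frac{\delta_j}{\theta_j}\,\mathrm P(E[a,j-1],\ j\text{ on})\,\mathrm P(j\text{ on},\ E[j+1,b]),\tag{B.4}$$
where the probabilities are evaluated just before the update of $j$.

If $j=a$, the first probability is $\theta_j$. If $j>a$, look back to the moment just before the last update of column $j-1$. Column $j$ has not changed since then. Either $E[a,j-1]$ has been created since that moment, or it already held then. In the second case, with $j$ on, that update destroys it with probability at least $p_{j-1}$. Hence
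$$\mathrm P(E[a,j-1],\ j\text{ on})\le\frac2{p_{j-1}}\,\Phi[a,j-1].$$
Likewise, the second probability in (B.4) is $\theta_b$ if $j=b$, and at most $(2/p_j)\Phi[j+1,b]$ if $j<b$. Induction on $b-a$, using the recursion for the Catalan numbers $\mathrm{Cat}_i\le4^i$, now gives
$$\Phi[a,b]\le\mathrm{Cat}_{b-a+1}\,\theta_b\prod_{j=a}^b\delta_j\prod_{j=a}^{b-1}\frac2{p_j^2}.$$

In each period all bonds are closed with positive probability, so $\mathrm E[X]<\infty$ and $\theta_j=O(\xi)$. A union bound over the source bonds gives $\theta_d\le\xi\,\mathrm E[X]$. Also $\Phi[1,d]\ge\xi(1-\sum_j\theta_j)$. Letting $\xi\downarrow0$ yields
$$\mathrm E[X]\ge8^{-d}\prod_jp_j^2\Big/\prod_j\delta_j.$$
Finally, for integer $r$, restart at the $r$th site counted by $X$. Monotonicity gives $\mathrm E[X]\le r-1+\mathrm P(X\ge r)\mathrm E[X]$. Thus $\mathrm P(X<r)\le r/\mathrm E[X]$ for all $r>0$. ∎

### B.6. Reservoirs

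A *$k$-source* at $v$ consists of a stopping time $\sigma$ and a set of integer times $s\ge\sigma$ at which $v$ is certified to be infected, with two properties. Membership of $s$ is $\mathcal F_s$-measurable. On $\{\sigma<\infty\}$, the set has at least $\eta_k^{-B}$ elements with conditional probability at least $1-\eta_k$, given $\mathcal F_\sigma$. We say that the source *starts* at $\sigma$.

Call a subtree $U$ *$k$-dense* if $|U|\le300\cdot2^k$ and $N(U)\ge2^k/300$.

**Lemma B.5.** *There is a constant $C_1$ such that, for every $B$, the following hold if $M$ is large enough.*

*(a) Suppose that $v$ lies in a $k$-dense tree $U$ and is infected at time $0$. With probability at least $\eta_k^{C_1}$, a $k$-source at $v$ starts at a fixed time $\sigma\le\eta_k^{-C_1}$. Only variables of $U$ and of its reserved descendants are used.*

*(b) Suppose that $N_v\ge1$ and $v$ is hit in cell $0$. With probability at least $q^2/4$, a $0$-source starts at $v$. Only variables of $v$ and of its reserved descendants are used.*

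*Proof.* In each case we find an event $G\in\mathcal F_\sigma$, given which there are too few infection times with probability at most $\eta_k/2$. By Markov's inequality, a source then starts on a sub-event of probability at least $\mathrm P(G)/2$. Put $L=2\lceil1/\lambda\rceil$, so that $L\ge10t$ for every engine.

For (b), form two engines from the reserved children of one unit. Let $G$ be the event that $v$ is safe in cells $0$ and $1$, and that Lemma B.1(b) succeeds for the first engine from cell $1$, with $R=L$. Then $\mathrm P(G)\ge q^2/2$. The second engine keeps $v$ half-full for $\lceil\lambda^{-B-2}\rceil$ further cells, except with probability at most $\lambda/4$. The independent safety marks of $v$ then supply enough infection times, except with probability at most $\lambda/4$.

For (a), we embed the model of Section B.5.

*Engines.* A unit has $8k_j^*$ reserved children, and $k_j^*\ge1/\lambda$. So at most $\lambda|U|$ units have more than half of their reserved children in $U$. We can therefore choose $N=\lceil2^k/600\rceil$ units at vertices of $U$, each providing four engines whose children lie outside $U$. These engines have $\zeta\le\lambda^M$. Their variables are disjoint from one another and from those of $U$.

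*Waves.* Walk around $U$, starting and ending at $v$ and traversing each edge twice. Give the two traversals different colours. List the vertices at even distance from $v$ at their first visit, and the others at their last visit. This is Sekanina's ordering [15]. It gives a list $y_1=v,y_2,\dots,y_{|U|}$, to which we append $y_{|U|+1}=v$. Consecutive entries are at most three steps of the walk apart.

A *wave* from position $a$ to position $b$ advances one position per cell. It requires two marked points in $[0,1/16)$ on each edge of the current stretch of the walk, in the colour of that traversal and the direction of travel. It also requires each intermediate entry to be safe in its cell of arrival and in the next cell. By (R3) and (R1), if $y_a$ is half-full when the wave starts, then $y_b$ is active when it arrives. A wave succeeds with probability at least $\lambda^{10|b-a|}$. If $a=b$, nothing is required.

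*Columns.* The *strong* columns are the chosen units, ordered by the positions of their vertices in $y_1,\dots,y_{|U|}$. Between consecutive strong columns at positions $a<b$, put *weak* columns at the positions $a+L/2,\ a+L,\dots$ that are less than $b$. There are $d\le C2^k$ columns, and neighbouring columns are at most $L/2$ positions apart.

Site $(j,s)$ will certify the following. For a weak column, its vertex is full in cell $sL$. For a strong column, its vertex is half-full in cells $sL-2t,\dots,sL$.

*Bonds.* A diagonal bond $(j,s)\to(j',s+1)$ requires a successful wave started in cell $sL$, together with one further event.

- If $j'$ is strong, the event is that of Lemma B.1(b), from the cell of arrival to cell $(s+1)L$. One engine serves arrivals from the left, and another serves arrivals from the right.
- If $j'$ is weak, the event is that its vertex is safe in cells $sL,\dots,(s+1)L$.

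A vertical bond $(j,s)\to(j,s+2)$ in a strong column requires the events of Lemma B.1(a) for all cells of $(sL,(s+2)L]$. The two remaining engines serve these bonds alternately. Vertical bonds in weak columns are closed. With these definitions, open bonds carry certificates from site to site.

The bonds use disjoint variables, except that the two bonds entering a weak site share an event of probability $q^{L+1}$. With extra randomisation, this event contains two independent events of probability $q^{L+1}/2\ge\lambda^{L/2}$, and we give one to each bond. There are at most $2|U|/L$ weak columns. After thinning, we have the model of Section B.5 with
$$\prod_jp_j\ge\eta_k^C,\qquad\prod_j\delta_j\le\lambda^{(M-2)N}.$$

*Entry.* Require $(v,0)$ to be safe, and a wave from $v$ to column $1$ to succeed. Require also that Lemma B.1(b), with $R=L$, succeeds for the unused left engine of that column. Choose the time origin of the columns so that this certifies the site $(1,s_0)$, where $s_0\in\{0,1\}$. Finally require the diagonal path from $(1,s_0)$ to $(d,s_0+d-1)$ to be open. Let $G$ be the event that all this happens. Then $\mathrm P(G)\ge\eta_k^C$, and $G\in\mathcal F_\sigma$ for a fixed $\sigma\le\eta_k^{-C}$.

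Every path from time at most $0$ to a site $(d,s)$ with $s\ge s_0+d-1$ meets this diagonal. So on $G$ at least $X-d$ sites of column $d$ are certified. Conditioning on $G$ can only increase $X$ stochastically.

*Exit.* From each certified site of column $d$, start a wave to position $|U|+1$, and require $v$ to be safe on arrival. These attempts are independent of each other and of everything above. Each certifies a different infection time of $v$, with probability at least $\eta_k^C$. At most $\sigma$ of these times precede $\sigma$.

Take $r=\eta_k^{-B-C'}$, with $C'$ a large constant. If $M$ is large, Lemma B.4 gives $\mathrm P(X<r\mid G)\le\eta_k/4$. If $X\ge r$, Chebyshev's inequality gives at least $\eta_k^{-B}$ infection times after $\sigma$, except with probability at most $\eta_k/4$. ∎

Fix $B=4C_1+6$, and then fix $M$.

**Lemma B.6.** *Suppose that a $k$-source starts at time $\sigma$ at a vertex $v$ of a $k$-region $D$. Given $\mathcal F_\sigma$, with probability at least $1-4\eta_k$ both of the following occur.*

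- *All vertices of $D$, and all their children, are hit.*
- *If $D$ contains a $(k+1)$-core, a $(k+1)$-source starts at $v$.*

*Apart from the given source, only variables of $D$, of its reserved descendants and of the edges to its children are used.*

*Proof.* Let $j\ge k$ be least such that $v$ lies in no $(j+1)$-dense subtree of $D$.

We first show that every vertex of $D$ is at distance less than $2^{j+1}$ from $v$. Otherwise $D$ contains a path of that length from $v$. Each vertex of the path lies in the range of a core of level at most $k$, and this range is contained in $D$. From these cores choose disjoint ones greedily, in decreasing order of level. Every vertex of the path is then within distance $128\cdot2^i$ of the first vertex of a chosen $i$-core, for some $i$. Hence the sum of $2^i$ over the chosen cores is at least $2^{j+1}/257$.

Keep a subfamily for which this sum lies between $2^{j+1}/257$ and $2^{j+1}$. Join its cores to the path by shortest paths. The resulting tree has at most $98\cdot2^{j+1}$ vertices, so it is $(j+1)$-dense. This is a contradiction.

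Two further facts follow. If $D$ contains a $(k+1)$-core then $j>k$, since otherwise joining that core to $v$ would give a $(j+1)$-dense tree. For the same reason $N_u<2^{j+1}$ for all $u\in D$. By (B.2), the vertices of $D$ and their children number at most $\lambda^{-C4^j}$.

For $i=k,\dots,j-1$ in turn, use the times of the $i$-source to start successive, non-overlapping trials of Lemma B.5(a) at level $i+1$. A trial lasts at most $\eta_i^{-2C_1}$. It succeeds with conditional probability at least $\eta_i^{2C_1}$, given the past. So an $(i+1)$-source starts except with probability at most $2\eta_i$.

Finally use the times of the $j$-source. By (R1) and (R2), a trial along the direct path hits a given target within $2^{j+1}$ cells, with probability at least $\eta_j^4$. The probability that the source supplies $\eta_j^{-B}$ times and that all the resulting trials miss the target is at most $\exp(-1/\eta_j)$. A union bound shows that all targets are hit except with probability at most $2\eta_j$. The total failure probability is at most $\sum_{i\ge k}2\eta_i\le4\eta_k$. ∎

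### B.7. Comparison with the static model

A *piece* is a region, or a single vertex, which is given level $-1$. Its *top* is its vertex of least depth. A $k$-region is partitioned into $(k-1)$-regions and single vertices, which we call its *parts*.

Put $\gamma_{-1}=q^2/4$, and $\gamma_k=1-4\eta_k$ for $k\ge0$. Let $\Gamma(c)$ be the product of the $\gamma_k$ over the pieces with top $c$. There is at most one such piece at each level, so $\Gamma(c)\ge g:=q^2/8$. Put $p_v=\lambda t_v/64$.

If $\epsilon\le g/(256e^3)$, Lemma B.3 applies with $p'_v=gp_v/2$. Consider the connection probability $F(a,b)$ as a function of the probabilities of the arcs to one pair of siblings. A self-avoiding route uses at most one of these arcs, so
$$F(a/2,a/2)\le\tfrac12\bigl(F(a,0)+F(0,a)\bigr).$$
We may therefore close one arc and double the probability of the other, without decreasing $F$. Do this for each pair in turn, and *reserve* the children whose arcs are closed. Then raise the probability of the arc from $v$ to each unreserved child $c$ to $p_v\Gamma(c)$. The conclusion of Lemma B.3 still holds.

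Let $D$ be a piece of level $k$ whose top is not reserved. Its *exits* are the unreserved children of its vertices that lie outside $D$. Its *outputs* are its vertices, its exits and a symbol $*$. Its *variables* are those of $D$, of its reserved descendants and of the edges to its exits. Disjoint pieces with unreserved tops have disjoint variables, because a chain of reserved vertices cannot pass through an unreserved top.

In the static model for $D$, start at the top and use only the nodes of level at most $k$ inside $D$. Give the arcs from $v$ to exits probability $p_v$. The output $*$ is attained if a node is reached from which a sure arc leads to a region of level $k+1$.

In the epidemic, suppose that the top is hit in a given cell. A vertex or exit is attained if it is certified to be hit. The output $*$ is attained if a $(k+1)$-source starts in $D$.

**Claim.** *There is a certification procedure, using only the variables of $D$, such that for every set $A$ of outputs,*
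$$\mathrm P(\text{the epidemic attains an element of }A)\ge\Gamma_D\,\mathrm P(\text{the static model does so}).\tag{B.5}$$
*Here $\Gamma_D$ is the product of the $\gamma_i$ over the pieces of level at most $k$ that have the same top as $D$.*

First let $D=\{v\}$. If $v\in A$ there is nothing to prove. If $*\in A$ and $N_v\ge1$, use Lemma B.5(b). Otherwise only the exits matter. By (R1), together with Lemma B.1(b) if $r(v)>0$, the vertex $v$ is active in $t_v$ cells with probability at least $q^2/2$. By (R2), the exits are then hit independently, each with probability at least $1-e^{-\lambda t_v/32}\ge p_v$. This proves (B.5) for single vertices.

Next, (B.5) is preserved when disjoint pieces are joined along the tree, each procedure being started at the first certified hit of its top. This is a comparison of the kind used by Kuulasmaa [10]. To see it, fix a target set, and let $u(c)$ be the probability of attaining it from the exit $c$. This probability does not depend on the cell in which $c$ is hit. The outcomes beyond different exits are independent of each other and of the piece above them.

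The probability of success from a piece is therefore its probability of attaining an independent random set. That set consists of its own outputs in the target set, together with each exit $c$ independently with probability $u(c)$. Induction from the bottom now gives (B.5) for the joined pieces, with the factor of the top piece. The factor of every lower piece is absorbed by the term $\Gamma(c)$ in the probability of the arc entering it.

Now let $D$ be a $k$-region, and assume the claim for its parts. Run their procedures. When the first of them attains $*$, a $k$-source starts, and we apply Lemma B.6 to it. The defining property of that source is unaffected by the other parts, since their variables are independent of its own.

We may assume that the static probability in (B.5) is positive. Let $A'$ consist of $A\setminus\{*\}$ and the outputs $*$ of the parts. In the static model, $A$ can be attained only if the parts attain $A'$. In the epidemic, Lemma B.6 shows that $A$ is attained with probability at least $\gamma_k$ times the probability that the parts attain $A'$. Applying (B.5) to the joined parts proves the claim for $D$.

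Finally, the truncated tree is partitioned into regions of the highest level and single vertices. Joining these pieces shows that the epidemic reaches depth $n$ with probability at least
$$g\Bigl(1-\exp\bigl(-\tfrac12\inf_S\phi_x(S)\bigr)\Bigr).$$
This is positive and does not depend on $n$. ∎

## Appendix C. Proof of Lemma 3.1

Since $\int_0^\infty t\,\mathrm P(Q>t)\,dt=m/2$, we can choose $\delta\le1$ and $R$ such that $\mathrm P(Q\ge\delta)\ge1/2$ and
$$\delta^2W\ge m'/2,\qquad\text{where}\quad W=\sum_{r=1}^Rrw_r,\quad w_r=\mathrm P(Q\ge(r+1)\delta).$$
The hazard rate is bounded, so $w_R>0$. In this appendix constants may depend on $Q$ and $m'$, and $\lambda$ is small.

*One star.* Consider a hub with $k$ leaves attached, in any surrounding tree. Divide time into cells of length $\delta$. Put $u_j=1$ if the hub is infected for at least half of cell $j$, and $u_j=0$ otherwise. The hub is *lit* once it has had $R$ consecutive ones. It *fails* if it later has $R$ consecutive zeros. We claim that
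$$\mathrm P(\text{the hub fails by cell }t)\le Ct\exp(-m'\lambda^2k/128).\tag{C.1}$$

A leaf can be infected at a given time only if an earlier arrow towards it has a mark covering that time. These events are independent for different leaves and have probability at most $\lambda$. So at least $k/2$ leaves are susceptible at the start of a given cell, except with probability $(4\lambda)^{k/2}$.

Run the contacts to these leaves on the clock of the hub's infected time. Each leaf independently, with probability at least $\lambda\delta w_r/4$, has its first contact before this clock reaches $\delta/2$, with a period of at least $(r+1)\delta$. Call cell $i$ *bad* if $u_i=1$ and, for some $r\le R$, fewer than $\lambda k\delta w_r/16$ leaves begin an infection in cell $i$ that lasts throughout cell $i+r$. Put $b=\lambda^2k\delta^2/64$. By Chernoff's inequality, a given cell is bad with probability at most
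$$(R+1)e^{-\lambda k\delta w_R/64}\le(R+1)e^{-bW}.$$

Let $y_j=\sum_{r\le R}w_ru_{j-r}$. If none of the preceding $R$ cells is bad, at least $\lambda k\delta y_j/16$ leaves are infected throughout cell $j$. At least half of their contacts, on average, carry a period of at least $\delta$. One such contact within the first $\delta/2$ of the hub's susceptible time forces $u_j=1$. So $u_j=0$ has conditional probability at most $e^{-by_j}$, given the past and the periods already drawn.

Suppose that the hub fails. Consider the pattern from its last run of $R$ ones to the first subsequent run of $R$ zeros. For each $r\le R$, every residue class modulo $r$ contains a step from a one to a zero. Hence
$$\sum_{j:\,u_j=0}y_j\ge\sum_{r\le R}rw_r=W.$$
Each zero of the pattern has $y_j\ge w_R$. The bound therefore remains true if the pattern is cut off at its $\lceil W/w_R\rceil$th zero, should it have that many. The cut pattern has bounded length, because its zeros are at most $R$ apart. A union bound over these patterns, their positions and the bad cells proves (C.1).

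*The tree.* Let $D=\lceil2000\log(1/\lambda)/(m'\lambda^2)\rceil$. Take a ray from $o$. For $i\ge0$, attach $D2^i$ leaves to its vertex at depth $2^i$, and call this vertex hub $i$. Put $t_i=\lceil\lambda^{-4\cdot2^i}\rceil$. By (C.1), hub $i$ fails by cell $2t_i$ with probability at most $C\lambda^{11\cdot2^i}$.

Suppose that hub $i$ is lit by cell $t_i$ and does not fail by cell $2t_i$. Then it is infected at some time in every $R$ consecutive cells between $t_i$ and $2t_i$. From any such time, compare the epidemic with the contact process whose recovery rate is the bound on the hazard rate. This shows that hub $i+1$ is lit within a further time $C2^i$ with conditional probability at least $\lambda^{2\cdot2^i}$.

There is room for $ct_i2^{-i}$ successive trials. The probability that they are all made and all fail is at most $\lambda^{11\cdot2^i}$. A success lights hub $i+1$ by cell $t_{i+1}$.

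Hub $0$ is lit by cell $t_0$ with probability at least $\lambda^2$. This exceeds the total error probability $C\sum_i\lambda^{11\cdot2^i}$. So with positive probability every hub is lit, and $\lambda_c(Q)\le\lambda$.

Now let $S$ consist of the ray up to depth $2^{i+1}-1$, together with its leaves, and take $x=\sqrt{m'}\lambda/100$. Then
$$\phi_x(S)\le\bigl(xe^{x^2D}\bigr)^{2^{i+1}}\le\bigl(ex\lambda^{-1/5}\bigr)^{2^{i+1}}\longrightarrow0\qquad\text{as }i\to\infty.$$
Hence $x_c\ge x$, and Theorem 2.1 gives $\lambda_c\ge\sqrt{m'}\lambda/2200$. ∎
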